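\documentclass[12pt,leqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\def\QQ{\mathbb Q}\def\RR{\mathbb R}\def\ZZ{\mathbb Z}
\def\GG{\mathbf G}\def\OO{\mathcal O}\def\BB{\mathcal B}\def\FF{\mathcal F}
\def\ord{\operatorname{ord}}
\def\RCom#1#2{#1/\kern-3pt/#2}

\title[Commensurated Subgroups and Drift]{Commensurated Subgroups of Arithmetic Groups, Contraction Groups and the Vanishing of Drift}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\section{Introduction}

\noindent{\bf The Margulis--Zimmer conjecture.}
A subgroup is \emph{commensurated} if it is commensurable with each of its conjugates. Margulis and Zimmer conjectured that a higher rank $S$-arithmetic group has only the evident commensurated subgroups. We prove this over number fields whenever the group of integral points is infinite. In particular the conjecture holds for uniform lattices in higher rank Lie groups and for $SL_2(\ZZ[1/p])$.

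Throughout, $K$ is a number field with ring of integers $\OO$ and set of archimedean places $S_\infty$, and $\GG<\mathbf{GL}_n$ is an absolutely almost simple, simply connected $K$-group. For a possibly infinite set of places $S\supseteq S_\infty$, a subgroup of $\GG(K)$ is \emph{$S$-arithmetic} if it is commensurable with $\GG(\OO_S)$. The \emph{$S$-rank} is $\sum_{v\in S}\operatorname{rank}_{K_v}\GG$. For $S=S_\infty$ we call it the \emph{$\infty$-rank}. The following terminology is that of Shalom and Willis \cite{SW}.

\begin{definition}
{\bf 1.} An $S$-arithmetic group has a {\bf standard description of commensurated subgroups} if each of its infinite commensurated subgroups is $S'$-arithmetic for some $S_\infty\subseteq S'\subseteq S$.

\noindent{\bf 2.} A group $\Gamma$ has the {\bf outer commensurator-normalizer property} if, for each homomorphism $\varphi$ of $\Gamma$ to a countable group $\Delta$, each subgroup of $\Delta$ commensurated by $\varphi(\Gamma)$ is commensurable with one normalized by $\varphi(\Gamma)$.
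\end{definition}

The conjecture predicts a standard description when the $S$-rank is at least $2$. Venkataramana \cite{Ve} proved it for arithmetic groups of $\QQ$-rank at least $2$. Shalom and Willis \cite[Theorem 1.3]{SW} proved it for Chevalley groups of $\infty$-rank at least $2$, and obtained the outer property for $\GG(\OO)$ in that case by means of bounded generation. Recently Shalom, Venkataramana and Willis \cite{SVW} proved the conjecture for all $K$-isotropic $\GG$ of $\infty$-rank at least $2$ and finite $S$. They leave open the case of $\infty$-rank one, and specifically $SL_2(\ZZ[1/p])$. These proofs all depend on unipotent elements, so they do not apply to uniform lattices. On the related Greenberg--Shalom question, see \cite{FML} for normal subgroups of lattices and \cite{BFML} for conditional results.

\medskip
\noindent{\bf The main results.}
Recall that $\GG(\OO)$ is infinite exactly when $\GG(K_v)$ is non-compact for some archimedean $v$.

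\begin{theorem}\label{main}
Assume that $\GG(\OO)$ is infinite.

\noindent{\bf 1.} If the $\infty$-rank is at least $2$, and $\GG(K_v)$ is a non-compact group with property (T) for some archimedean $v$, then every group commensurable with $\GG(\OO)$ has the outer commensurator-normalizer property.

\noindent{\bf 2.} If the $S$-rank is at least $2$, then every $S$-arithmetic subgroup of $\GG(K)$ has a standard description of commensurated subgroups.
\end{theorem}

Neither part assumes that $\GG$ is $K$-isotropic, and the congruence subgroup property is not used. Part {\bf 2} and Margulis' arithmeticity theorem give the following.

\begin{corollary}
{\bf 1.} Let $\Gamma$ be an irreducible lattice in a connected semisimple Lie group with finite center, no compact factors and real rank at least $2$. Every commensurated subgroup of $\Gamma$ is finite or of finite index.

\noindent{\bf 2.} An infinite commensurated subgroup of $SL_2(\ZZ[1/p])$ has finite index or is commensurable with $SL_2(\ZZ)$. An infinite commensurated subgroup of $SL_2(\QQ)$ is $S$-arithmetic for some $S$.
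\end{corollary}

As in \cite{SW}, we work with homomorphisms to totally disconnected locally compact (t.d.l.c.) groups. Part {\bf 2} rests on the next theorem, which does not require property (T).

\begin{theorem}\label{sub}
Assume that $\GG(\OO)$ is infinite and that the $S$-rank is at least $2$. Let $\varphi$ be a homomorphism from an $S$-arithmetic group $\Gamma$ to a second countable t.d.l.c.\ group $H$, and let $U<H$ be compact and open. Then
$$\log\,[U:U\cap\varphi(\gamma)U\varphi(\gamma)^{-1}]=o(\|\gamma\|)\qquad(\gamma\in\Gamma\cap\GG(\OO)),$$
where $\|\cdot\|$ is a word length on $\Gamma\cap\GG(\OO)$.
\end{theorem}

\medskip
\noindent{\bf The method.}
Induce $\varphi$ to a cocycle over $\Gamma\backslash G$, where $G$ is the ambient semisimple group, and consider the average rate at which an element $a\in G$ distorts a compact open subgroup. We identify this \emph{drift} with the average logarithmic modulus of $a$ on a measurable family of contraction groups. For a single automorphism this corresponds to a theorem of Baumgartner and Willis \cite{BW}. If the centralizer of $a$ has a spectral gap, the drift turns out to be the logarithm of a rational number. At an archimedean place $a$ has roots of all orders, which forces the drift to vanish.

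Centralizers of singular elements play a similar part in Margulis' superrigidity theorem \cite{Ma}. The plan of proving subexponential growth, by averaging measures along a centralizer, and then applying a form of property (T) comes from the work of Brown, Fisher and Hurtado \cite{BFH}.

The conjecture remains open when $\GG(\OO)$ is finite, and we prove nothing in positive characteristic. See Section~\ref{beyond}.

\section{Preliminaries}

\subsection{Compact open subgroups}
Until Section~\ref{beyond}, $H$ is a second countable t.d.l.c.\ group. Its set $\BB(H)$ of compact open subgroups is countable. The inequality
\begin{equation}\label{tri}
[U:U\cap W]\le[U:U\cap V]\,[V:V\cap W]
\end{equation}
shows that $d(V,W)=\log[V:V\cap W]+\log[W:V\cap W]$ is a metric on $\BB(H)$. Given $\varphi:\Gamma\to H$, we write $\gamma\cdot V=\varphi(\gamma)V\varphi(\gamma)^{-1}$. For a fixed $U\in\BB(H)$ we put $\ell(\gamma)=d(U,\gamma\cdot U)$, a subadditive function on $\Gamma$.

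The scale $s(h)=\min_V[hVh^{-1}:V\cap hVh^{-1}]$ satisfies $s(h^n)=s(h)^n$ for $n\geq 1$. Moreover $s(h)=s(h^{-1})=1$ if and only if $h$ normalizes a member of $\BB(H)$ (\cite{Wi}, \cite[Theorem 2.2]{SW}). Hence
\begin{equation}\label{scale}
\ell(\gamma^n)=o(n)\ \Longrightarrow\ \gamma\text{ fixes a point of }\BB(H).
\end{equation}

If $\Lambda$ is commensurated in a countable group $\Gamma$, the completion $\RCom\Gamma\Lambda$ of \cite[\S3]{SW} is a second countable t.d.l.c.\ group. The image of $\Gamma$ in it is dense, and $\Lambda$ is the preimage of a compact open subgroup.

We need a canonical form of the theorem of Schlichting \cite{Sch} and Bergman--Lenstra \cite{BL}. The construction follows Wagner \cite{Wa}.

\begin{lemma}\label{center}
To each non-empty bounded set $\FF\subseteq\BB(H)$ one can assign $c(\FF)\in\BB(H)$, equivariantly under $\operatorname{Aut}(H)$ and as a Borel function of $\FF\in\{0,1\}^{\BB(H)}$. In particular, a group of automorphisms with a bounded orbit in $\BB(H)$ has a fixed point.
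\end{lemma}

\begin{proof}
For a finite intersection $I$ of members of $\FF$, let $k(I)=\max_{F\in\FF}[I:I\cap F]$. This does not increase when $I$ shrinks. Let $k$ be its least value. The set $\mathcal I$ of those $I$ with $k(I)=k$ is closed under intersection. For $I\in\mathcal I$ put
$$E(I)=\bigcap\{IF: F\in\FF,\ [I:I\cap F]=k\}.$$
If $J\le I$ lie in $\mathcal I$ and $[J:J\cap F]=k$, then $[I:I\cap F]=k$ and $JF=IF$. Hence $E(I)\subseteq E(J)$, and $E(J)$ is a union of at most $\sup_{F\in\FF}[F:F\cap I]<\infty$ cosets $Ih$. So the directed union $E=\bigcup_{J\in\mathcal I}E(J)$ is a finite union of such cosets, and it contains $e$. Set $c(\FF)=\{h:hE=E\}$, a subgroup lying between $I$ and $E$. The construction involves no choices, and its quantifiers range over countable sets. It is therefore equivariant and Borel.
\end{proof}

\begin{lemma}\label{vector}
Let $f\in L^2(H)$ be a unit vector. Then $d(U,\alpha(U))$ is bounded as $\alpha$ ranges over the Haar measure preserving automorphisms with $\|\alpha f-f\|\le1/8$.
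\end{lemma}

\begin{proof}
Let $\lambda$ be the left regular representation and $u(h)=\langle\lambda(h)f,f\rangle$. Then $u\in C_0(H)$. Since $u(h)=\langle\lambda(\alpha(h))\alpha f,\alpha f\rangle$, we have $|u\circ\alpha-u|\le1/4$. Choose $W\in\BB(H)$ on which $|u|\ge3/4$. All the groups $\alpha(W)$ lie in the compact set $\{|u|\ge1/2\}$, so $[\alpha(W):W\cap\alpha(W)]$ is bounded. This index equals $[W:W\cap\alpha(W)]$ because $\alpha$ preserves measure. Finally, $d(U,\alpha(U))\le d(W,\alpha(W))+2d(U,W)$.
\end{proof}

A compactly generated $H$ has a compact symmetric generating set $\Sigma=U\Sigma U\supseteq U$. Any dense subgroup contains a finite set $F$ with $\Sigma=FU$, and then
\begin{equation}\label{gen}
\Sigma^n=F^nU\qquad(n\ge1).
\end{equation}

A locally compact group is \emph{locally elliptic} if each compact subset lies in a compact subgroup. By results of Platonov, this property passes to closed subgroups and to extensions. Moreover every locally compact group has a largest locally elliptic closed normal subgroup, its \emph{locally elliptic radical}, and the quotient by it has trivial radical \cite[\S4.D]{CH}. In $H$, the closure of an increasing union of compact subgroups is locally elliptic. To see this, apply \eqref{gen} to the compactly generated open subgroups of that closure.

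\subsection{Arithmetic groups}
Let $S\supseteq S_\infty$ be finite, of $S$-rank at least $2$, and let $\Gamma$ be $S$-arithmetic. Write $G_v=\GG(K_v)$. Let $G_S$ be the product of the \emph{non-compact} $G_v$ with $v\in S$. We call these its factors, and define $G_\infty$ in the same way using $S_\infty$. For $g\in G_S$, let $|g|$ be the displacement of a base point in the associated product of symmetric spaces and buildings. We use the following known results.

\smallskip
\noindent{\bf (A1)} $\Gamma$ is a finitely generated lattice in $G_S$, is Zariski dense in $\GG$, and projects densely to each proper subproduct. Each factor is perfect, is simple modulo its finite center, has no proper unbounded open subgroup, and is connected if archimedean \cite{Ma,PR,Pr2}. By the Howe--Moore theorem, a vector in a unitary representation of a factor is invariant once it is fixed by an unbounded subgroup. Also, an element generating an unbounded subgroup of a factor is mixing on $\Gamma\backslash G_S$.

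\smallskip
\noindent{\bf (A2)} (Normal Subgroup Theorem \cite[VIII.2.6]{Ma}.) Normal subgroups of $\Gamma$ are finite or of finite index. In particular $\Gamma$ has finite abelianization, so under any $\varphi:\Gamma\to H$ conjugation by $\Gamma$ preserves Haar measure.

\smallskip
\noindent{\bf (A3)} Word length on $\Gamma$ is quasi-isometric to $|\cdot|$ \cite{LMR}. Consequently there is a Borel fundamental domain $\mathcal D\subset G_S$ such that, for each $g\in G_S$, the word length of the element $\gamma$ with $xg\in\gamma\mathcal D$ is square integrable in $x\in\mathcal D$ \cite[\S2]{Sh}.

\smallskip
\noindent{\bf (A4)} Let $\Gamma=\GG(\OO_S)$. No factor of $G_S$ has almost invariant vectors in $L^2_0(\Gamma\backslash G_S)$ \cite{Cl}. If $G_S$ consists of one archimedean factor, then a tensor power of this representation embeds in a multiple of the regular one \cite{Co}. In that case no closed non-amenable subgroup has almost invariant vectors in it.

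\smallskip
\noindent{\bf (A5)} (Shalom \cite[Theorems 6.1, 4.1 and \S2]{Sh}.) A compactly generated second countable group without property (T) has an irreducible unitary representation with non-zero reduced first cohomology. If $G_S$ has at least two factors and $\pi$ is a unitary representation of $\Gamma$ with $\overline H^1(\Gamma,\pi)\ne0$, then some non-zero subrepresentation of $\pi$ extends continuously to one of the factors.

\section{Contraction Groups and the Vanishing of Drift}

In this section $\Gamma$ is a lattice in a second countable locally compact group $G$, and $\varphi:\Gamma\to H$ is a homomorphism. Let $m$ be the invariant probability measure on $X=\Gamma\backslash G$. We regard $\Gamma$-invariant functions on $G$ as functions on $X$.

A \emph{family} is a Borel map $V:G\to\BB(H)$ with $V(\gamma g)=\gamma\cdot V(g)$. It is \emph{integrable} if
$$\Phi(g)=\int_Xd(V(x),V(xg))\,dm(x)$$
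is finite for all $g$. The function $\Phi$ is then measurable, symmetric and subadditive, and so is bounded on compact sets. In the setting of (A3), the family equal to $\gamma\cdot U$ on $\gamma\mathcal D$ is integrable.

Fix an integrable family $V$. The \emph{drift} of $a\in G$ is
$$\delta(a)=\lim_{n\to\infty}\frac1n\int_X\log\,[V(xa^n):V(xa^n)\cap V(x)]\,dm(x).$$
The limit exists by \eqref{tri}, and $\Phi(a^n)/n\to\delta(a)+\delta(a^{-1})$.

\subsection{The Drift is a Modulus}\label{contr}
Let $D$ be a countable subgroup of the centralizer of $a$, with $a\in D$. For finite non-empty $F\subset D$ put $V^F(g)=\bigcap_{z\in F}V(gz)$, and define
$$C^F(g)=\overline{\bigcup_{n\ge0}\ \bigcap_{k\ge n}V^F(ga^k)},\qquad C(g)=\bigcap_FC^F(g).$$
These are locally elliptic closed subgroups of $H$. Since $C^F(gz)=C^{zF}(g)$ for $z\in D$, we have
\begin{equation}\label{inv}
C(\gamma gz)=\gamma\cdot C(g)\qquad(\gamma\in\Gamma,\ z\in D).
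\end{equation}

A compact open set meets a decreasing intersection of closed sets if and only if it meets each of them. It meets the closure of a union if and only if it meets one of the terms. Hence, for compact open $O\subseteq H$, the set of $g$ with $C(g)\cap O\neq\emptyset$ is Borel. Thus $C$ is a Borel map to the Chabauty space $\operatorname{Sub}(H)$ of closed subgroups.

For a closed subgroup $T$ and $W,W'\in\BB(H)$, let $r_T(W,W')$ be the ratio of the measures of $T\cap W$ and $T\cap W'$ for a Haar measure on $T$. Explicitly,
$$r_T(W,W')=\frac{[T\cap W:T\cap W\cap W']}{[T\cap W':T\cap W\cap W']}\in\QQ_{>0}.$$
The numerator counts the cosets of $W\cap W'$ in $W$ that meet $T$, and similarly for the denominator. This has two consequences. First,
\begin{equation}\label{dom}
\sum_{p\text{ prime}}|\ord_p r_T(W,W')|\log p\le d(W,W').
\end{equation}
Second, if closed subgroups $T_n$ decrease to $T$, or increase to a dense subgroup of $T$, then the two counts for $T_n$ are eventually equal to those for $T$.

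By \eqref{inv}, the formula $\beta(z,x)=r_{C(x)}(V(xz),V(x))$ defines a function on $D\times X$, and
\begin{equation}\label{coc}
\beta(zz',x)=\beta(z,x)\,\beta(z',xz).
\end{equation}

\begin{proposition}\label{modulus}
$\displaystyle\int_X\log\beta(a,x)\,dm(x)=\delta(a)$. In particular, if $\delta(a)>0$ then $C(g)$ is non-trivial on a set of positive measure.
\end{proposition}

\begin{proof}
The computation imitates the proof of Pinsker's formula in entropy theory. For equivariant maps $A$ to compact open subgroups and $B$ to compact subgroups, put $h(A|B)=\int_X\log[B:A\cap B]\,dm$. This does not increase when $B$ shrinks, and
$$h(A\cap A'|B)=h(A|B)+h(A'|A\cap B).$$

Fix $F\ni e$. Write $V_k(g)=V(ga^k)$, $W_k(g)=V^F(ga^k)$ and $W_I=\bigcap_{k\in I}W_k$. Let
$$\eta=h(W_0|W_{[1,\infty)})=\lim_{j\to\infty}h(W_0|W_{[1,j]})<\infty.$$
The chain rule and the invariance of $m$ give
$$h(W_{[0,n-1]}|W_{[n,\infty)})=n\eta,\qquad h(W_{[0,n-1]}|W_n)=\sum_{j=1}^nh(W_0|W_{[1,j]})=n\eta+o(n).$$
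Now expand both quantities by splitting off $W_0$ first:
\begin{align*}
n\eta&=h(W_0|W_{[n,\infty)})+h(W_{[1,n-1]}|W_0\cap W_{[n,\infty)}),\\
n\eta+o(n)&=h(W_0|W_n)+h(W_{[1,n-1]}|W_0\cap W_n).
\end{align*}
Each term on the right of the first line is at most the term below it. Hence
$$h(W_0|W_{[n,\infty)})=h(W_0|W_n)+o(n)=n\delta(a)+o(n),$$
where the last equality holds because $d(V_0,W_0)$ is integrable. The quantity $\psi(n)=h(V_0|W_{[n,\infty)})$ differs from the left side by at most $h(W_0|V_0)$. So $\psi(n)/n\to\delta(a)$.

On the other hand,
$$\psi(n)-\psi(n-1)=h(V_0|W_{[n,\infty)})-h(V_1|W_{[n,\infty)})=\int_X\log r_{W_{[n,\infty)}}(V_1,V_0)\,dm.$$
By \eqref{dom} and dominated convergence this tends to $\int_X\log r_{C^F}(V_1,V_0)\,dm$, which therefore equals $\delta(a)$. Let $F$ increase to $D$ and use dominated convergence again.
\end{proof}

\subsection{Flows Have No Drift}
We say that a closed subgroup $L<G$ has a \emph{spectral gap} if it has no almost invariant vectors in $L^2_0(X)$. There is then a probability measure $\nu$ on $L$, with continuous compactly supported density, whose averaging operator on $L^2_0(X)$ has norm $\theta<1$ \cite[Appendix G]{BHV}. For measurable $E\subseteq X$ this gives
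$$\int_L m(E\triangle Es^{-1})\,d\nu(s)\ge2(1-\theta)\,m(E)(1-m(E)).$$
Summing over the sets $E=\{f>k\}$, $k\in\ZZ$, we obtain for integrable $f:X\to\ZZ$
\begin{equation}\label{poin}
\Big\|f-\int f\,dm\Big\|_1\le\iint|f(x)-f(y)|\,dm\,dm\le\frac1{1-\theta}\int_L\|f(\cdot\,s)-f\|_1\,d\nu(s).
\end{equation}

\begin{theorem}\label{zero}
Let $(a^t)_{t\in\RR}$ be a one-parameter subgroup of $G$ that is mixing on $X$ and commutes with a closed subgroup $L$ having a spectral gap. Then $\Phi(a^t)=o(t)$ for every integrable family.
\end{theorem}

\begin{proof}
It suffices to show that $\delta(a)=0$, since the same argument applies to $a^{-1}$. Let $D$ be generated by $\{a^t:t\in\QQ\}$ and a countable dense subgroup $L_0$ of $L$. For a prime $p$ put $\chi_p(z)=\int_X\ord_p\beta(z,x)\,dm$. By \eqref{dom} and \eqref{coc}, this is a homomorphism $D\to\RR$. By Proposition~\ref{modulus}, $\delta(a)=\sum_p\chi_p(a)\log p$.

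We claim that $\chi_p(z)\in\ZZ$ for $z=a^{1/j}$, $j\ge1$. It follows that $\chi_p(a)\in j\ZZ$ for all $j$, so that $\chi_p(a)=0$, as required.

Write $\chi=\chi_p(z)$ and $b_n=\ord_p\beta(z^n,\cdot)$. An element $s\in L_0$ commutes with $z$, so \eqref{coc} gives
$$b_n(xs)-b_n(x)=\ord_p\beta(s,xz^n)-\ord_p\beta(s,x).$$
Hence $\|b_n(\cdot\,s)-b_n\|_1\le2\Phi(s)/\log p$ for $s\in L_0$. The left side is continuous in $s\in L$, and $\Phi$ is locally bounded. So \eqref{poin} yields a constant $M$ with
$$\|b_n-n\chi\|_1\le M\qquad(n\ge1).$$

We finish with an argument familiar from the study of tight cocycles \cite{MS}. Choose an integer $k>4\pi M$ and define a unitary operator on $L^2(X)$ by
$$Tf(x)=e^{2\pi i(b_1(x)-\chi)/k}f(xz).$$
Then $T^n1=e^{2\pi i(b_n-n\chi)/k}$, so $|\langle T^n1,1\rangle-1|\le1/2$ for all $n$. By the mean ergodic theorem, $T$ fixes some $f\ne0$. As $z$ is ergodic, $|f|$ is constant. As $b_1$ takes integer values, $f^k(xz)=e^{2\pi i\chi}f^k(x)$. A mixing transformation has no eigenvalue other than $1$, so $\chi\in\ZZ$.
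\end{proof}

\begin{corollary}\label{mean}
Let $S$ be finite, of $S$-rank at least $2$, and let $\Gamma=\GG(\OO_S)$. For each integrable family on $G_S$, and each archimedean factor $G_v$, one has $\Phi(g)=o(|g|)$ on $G_v$.
\end{corollary}

\begin{proof}
By the Cartan decomposition and subadditivity, it suffices to treat $a^t=\exp(t\omega)$, where $\omega$ spans an edge of a Weyl chamber of $G_v$. If $G_S$ has another factor, take it for $L$. Otherwise $G_v$ has real rank at least $2$, and the centralizer of $\omega$ contains a closed non-compact semisimple subgroup $L$. In both cases Theorem~\ref{zero} applies, by (A1) and (A4).
\end{proof}

\section{Bounded and Sublinear Growth}

In this section we pass from the average estimate of Corollary~\ref{mean} to estimates for individual elements, and prove Theorem~\ref{sub}.

\subsection{The Case of a Kazhdan Factor}

\begin{proposition}\label{kazh}
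Under the hypotheses of part {\bf 1} of Theorem~\ref{main}, for every $\varphi:\GG(\OO)\to H$ the group $\Gamma=\GG(\OO)$ fixes a point of $\BB(H)$.
\end{proposition}

\begin{proof}
Write $G_\infty=G_1\times G_2$, where $G_1$ is a factor with property (T) and $G_2$ may be trivial. By (A2), conjugation is a unitary representation of $\Gamma$ on $L^2(H)$. Let $\Pi$ be the induced representation of $G_\infty$, realized on $\Gamma$-equivariant maps $G_\infty\to L^2(H)$.

Let $V$ be the integrable family given by (A3), and normalize Haar measure so that $U$ has measure $1$. The unit vector $\xi(g)=1_{V(g)}$ satisfies, by Jensen's inequality,
$$\langle\Pi(g)\xi,\xi\rangle=\int_Xe^{-d(V(x),V(xg))/2}\,dm\ge e^{-\Phi(g)/2}.$$
By Corollary~\ref{mean}, $\langle\Pi(\nu)^n\xi,\xi\rangle\ge e^{-o(n)}$ for every compactly supported probability measure $\nu$ on $G_1$. So $\|\Pi(\nu)\|=1$ for all such $\nu$, and property (T) provides a non-zero $G_1$-invariant vector. Its absolute value is a map $F:G_2\to L^2(H)$ with $F\geq 0$ and $F(\gamma_2g)=\gamma F(g)$, where $\gamma_2$ denotes the projection of $\gamma$. Since $\Gamma$ is dense in $G_2$, the norm $\|F(g)\|$ is essentially constant.

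Take $0\le\psi\in C_c(G_2)$, $\psi\ne0$, and set $f=\int\psi(g)F(g)\,dg\ne0$. Then $\gamma f=\int\psi(\gamma_2^{-1}g)F(g)\,dg$, which tends to $f$ as $\gamma_2\to e$. By Lemma~\ref{vector} there is an open identity neighborhood $\Omega\subseteq G_2$ such that $\ell$ is bounded on $\{\gamma:\gamma_2\in\Omega^{-1}\Omega\}$. Hence the sets
$$\FF_g=\{\gamma\cdot U:\gamma_2\in g\Omega\}\qquad(g\in G_2)$$
are non-empty and bounded. By Lemma~\ref{center}, $g\mapsto c(\FF_g)$ is a $\Gamma$-equivariant Borel map from $G_2$ to the countable set $\BB(H)$. It takes some value $W$ on a set $A$ of positive measure. Every $\gamma$ with $\gamma_2$ in the identity neighborhood $AA^{-1}$ fixes $W$. These elements generate $\Gamma$, because $G_2$ is connected and $\Gamma$ is dense in it.
\end{proof}

\subsection{The Case of Rank One Factors}
Here $\Gamma=\GG(\OO_S)$, $\Gamma_\infty=\GG(\OO)$, and all factors of $G_\infty$ have real rank one. We assume that one of the following holds:
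\begin{itemize}
\item $S=S_\infty$, and $G_\infty$ has at least two factors;
\item $S=S_\infty\cup\{v\}$, $G_\infty$ has one factor, and $G_v$ is a non-archimedean factor.
\end{itemize}
Fix $\varphi:\Gamma\to H$, and let $X=\Gamma\backslash G_S$.

\begin{lemma}\label{good}
There is a family $V$ on $G_S$ with the following properties.
\begin{enumerate}
\item For compact $Q\subset G_S$, the function $d(V(x),V(xq))$ is bounded on $X\times Q$.
\item For $q\in G_\infty$, the function $x\mapsto d(V(x),V(xq))$ has compact support in $X$ and is continuous almost everywhere.
\end{enumerate}
\end{lemma}

\begin{proof}
We first define a $\Gamma_\infty$-equivariant $V$ on $G_\infty$. If $\GG$ is $K$-isotropic, it has $K$-rank one. Reduction theory \cite{Pr1} then gives a locally finite collection of disjoint closed horoballs, indexed $\Gamma_\infty$-equivariantly by the proper parabolic $K$-subgroups $\mathbf P$. Let $B_{\mathbf P}\subset G_\infty$ be their preimages. The complement $Y$ of their interiors is compact modulo $\Gamma_\infty$. If $\GG$ is $K$-anisotropic there are no horoballs, and we put $Y=G_\infty$.

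We check that $\ell$ is bounded on each stabilizer $\Gamma_{\mathbf P}=\Gamma_\infty\cap\mathbf P(K)$. Let $\mathbf R$ be the unipotent radical of $\mathbf P$, and let $\mathbf T<\mathbf P$ be a maximal $K$-split torus. All archimedean ranks equal one, so $Z_\GG(\mathbf T)/\mathbf T$ is compact at each archimedean place. Hence $\mathbf T(\OO)\mathbf R(\OO)$ has finite index in $\Gamma_{\mathbf P}$.

For $u\in\mathbf R(\OO)$, (A3) gives $\ell(u^n)=O(\log n)$, so $\ell$ is bounded on $\langle u\rangle$ by \eqref{scale}. This is the distortion argument of \cite[Proposition 6.10]{SW}. The nilpotent group $\mathbf R(\OO)$ is a product of finitely many cyclic subgroups, so $\ell$ is bounded on it.

If $\OO^\times$ is finite, so is $\mathbf T(\OO)$. Otherwise choose a $K$-homomorphism $\mathbf{SL}_2\to\GG$ taking the diagonal torus onto $\mathbf T$ \cite[Th\'eor\`eme 7.2]{BT}. The preimage of $\Gamma_\infty$ in $SL_2(\OO)$ has finite index, and so has the outer commensurator-normalizer property by \cite[Theorem 1.3]{SW}. Apply that property to a countable dense subgroup $\Delta<H$ containing $\varphi(\Gamma)$, and to its subgroup $\Delta\cap U$. It follows that $\ell$ is bounded on a finite index subgroup of $\mathbf T(\OO)$.

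By Lemma~\ref{center}, $\Gamma_{\mathbf P}$ fixes some $U_{\mathbf P}\in\BB(H)$. We may choose these equivariantly in $\mathbf P$. Put $V=U_{\mathbf P}$ on $B_{\mathbf P}$. For the rest of $G_\infty$ choose a relatively compact Borel fundamental domain $\mathcal D$ with null boundary, and put $V=\gamma\cdot U$ on $\gamma\mathcal D$. Then $V$ takes finitely many values on each compact set. It is locally constant off a closed null set, and also off $Y$. If $Q\subset G_\infty$ is compact, connected and contains $e$, then $V$ is constant on $gQ$ unless $g\in YQ^{-1}$. This proves (1) and (2) when $S=S_\infty$.

Now let $S=S_\infty\cup\{v\}$ and $J=\GG(\OO_v)$. Since $G_S=\Gamma(G_\infty\times J)$ and $\Gamma\cap(G_\infty\times J)=\Gamma_\infty$, the map $V$ extends uniquely to a right $J$-invariant family on $G_S$. Property (2) persists, as does (1) for $Q\subset G_\infty$.

For compact $Q\subset G_v$, cover $JQ$ by finitely many cosets $\gamma J$ with $\gamma\in\Gamma$. It then suffices to bound, for each fixed $\gamma\in\Gamma$, the function
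$$w(g)=d\big(V(g),\gamma\cdot V(\gamma^{-1}g)\big)\qquad(g\in G_\infty).$$
This function is locally bounded and invariant under $\Gamma_\infty\cap\gamma\Gamma_\infty\gamma^{-1}$. It is locally constant off the closed set $Y\cup\gamma Y$, which is compact modulo that group. As $G_\infty$ is connected, each value of $w$ is attained within distance $1$ of $Y\cup\gamma Y$. So $w$ is bounded.
\end{proof}

\begin{proposition}\label{rankone}
One has $\ell(\gamma)=o(|\gamma|)$ for $\gamma\in\Gamma_\infty$.
\end{proposition}

\begin{proof}
Let $V$ be as in Lemma~\ref{good}. Let $(a^t)$ be a split one-parameter subgroup of an archimedean factor, and let $L$ be another factor of $G_S$. We show that
\begin{equation}\label{unif}
\sup_{x\in X}d(V(x),V(xa^n))=o(n).
\end{equation}
The proposition then follows from Lemma~\ref{good}(1) and the Cartan decomposition in each archimedean factor, since $V(\gamma)=\gamma\cdot V(e)$.

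Suppose that $d(V(x_j),V(x_ja^{n_j}))\ge\eta n_j$, where $\eta>0$ and $n_j\to\infty$. By Corollary~\ref{mean} there is an integer $r\geq 1$ with $\Phi(a^r)<\eta r$. By Lemma~\ref{good}(2) there is $f\in C_c(X)$ with
$$f(x)\ge d(V(x),V(xa^r))\quad\text{for all }x,\qquad\int f\,dm<\eta r.$$
Put $k_j=\lfloor n_j/r\rfloor$. Along a subsequence, the uniform measures on the points $x_ja^{ir}$, $0\le i<k_j$, converge vaguely to a measure $\mu$ of mass at most $1$.

Fix $l\in L$. It commutes with $a$, so Lemma~\ref{good}(1) gives
$$\eta n_j-O_{l,r}(1)\le d\big(V(x_jl),V(x_jla^{rk_j})\big)\le\sum_{i<k_j}f(x_ja^{ir}l).$$
Hence $\eta r\le\int f(xl)\,d\mu(x)$ for every $l\in L$.

Let $\nu$ be a measure on $L$ as in \eqref{poin}, which exists by (A4), and put $f_k(x)=\int f(xl)\,d\nu^{*k}(l)$. Then $\eta r\le\int f_k\,d\mu$, and $f_k\to\int f\,dm$ in $L^2(m)$. The functions $f_k$, $k\ge1$, are uniformly bounded. They are equicontinuous along $L$ because $\nu$ has a continuous density. They are equicontinuous along the other factors because these commute with $L$. So the convergence holds at every point of $X$. Dominated convergence now gives $\eta r\le\mu(X)\int f\,dm<\eta r$. This contradiction proves \eqref{unif}.
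\end{proof}

\begin{proof}[Proof of Theorem~\ref{sub}]
By restricting $\varphi$, we may assume that $\Gamma\le\GG(\OO_S)$. We may also assume that $S=S_\infty$ if the $\infty$-rank is at least $2$, and that $S=S_\infty\cup\{v\}$ otherwise.

Let $I=\GG(\OO_S)/\Gamma$. As in \cite[Proposition 5.1]{SW}, $\varphi$ induces a homomorphism $\GG(\OO_S)\to H^I\rtimes\operatorname{Sym}(I)$, under which $\Gamma$ acts on the coordinate of the trivial coset through $\varphi$. The displacement of $U^I$ by $\gamma\in\Gamma$ is at least $\ell(\gamma)$. So we may take $\Gamma=\GG(\OO_S)$.

If some archimedean factor has rank at least $2$, it has property (T), and $\ell$ is bounded by Proposition~\ref{kazh}. Otherwise Proposition~\ref{rankone} applies.
\end{proof}

\section{Property (T) for the Completion}

Shalom has announced, in lectures at IPAM, results on the property (T) side of the Margulis--Zimmer problem. The next proposition is deduced from his theorems in (A5), and may overlap with those results.

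\begin{proposition}\label{T}
Let $S$ be finite, and suppose that $G_S$ has at least two factors. Let $\Gamma$ be $S$-arithmetic and let $\varphi:\Gamma\to H$ have dense image. If $\Lambda=\varphi^{-1}(U)$ is unbounded in every factor of $G_S$, then $H$ has property (T).
\end{proposition}

\begin{proof}
The group $H$ is compactly generated and unimodular, by (A1) and (A2). Let $\Sigma$ be as in \eqref{gen}. If the conclusion fails, (A5) gives an irreducible unitary representation $\pi$ with $\overline H^1(H,\pi)\ne0$. We first show that $\overline H^1(\Gamma,\pi\circ\varphi)\ne0$.

Every cohomology class contains a cocycle that vanishes on $U$. Such cocycles are functions on $H/U$. They form a Hilbert space for the norm $(\int_\Sigma\|b\|^2)^{1/2}$, and convergence in this norm implies locally uniform convergence. So there is such a cocycle $b\ne0$ orthogonal to the coboundaries of all $U$-fixed vectors $\xi$. Since $\pi(s^{-1})b(s)=-b(s^{-1})$, we have
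\begin{equation}\label{harm}
0=\int_\Sigma\langle b(s),\pi(s)\xi-\xi\rangle\,ds=-2\Big\langle\int_\Sigma b,\ \xi\Big\rangle.
\end{equation}
The vector $\int_\Sigma b$ is itself $U$-fixed, so it is zero.

Partition $\Sigma$ into the finitely many non-empty open sets of the form $sU\cap Us'$. For each of them choose an element of $\Gamma$ mapping into it, and give that element a weight equal to the Haar measure of the set. Both this measure on $\Gamma$ and its image under inversion project to the uniform measure on $\Sigma/U$. Their average $\mu$ is symmetric and finitely supported. It satisfies
$$\sum_\gamma\mu(\gamma)\,b(\varphi(\gamma))=0,\qquad\sum_\gamma\mu(\gamma)\,\|b(\varphi(\gamma))\|^2>0.$$
By the computation in \eqref{harm}, $b\circ\varphi$ is orthogonal in $L^2(\mu)$ to \emph{every} coboundary of $\Gamma$. So it is not a limit of coboundaries.

By density, $\pi\circ\varphi$ is irreducible. By (A5) it extends continuously to a factor $G_v$. Some non-zero vector is fixed by an open subgroup of $U$, hence by a finite index subgroup of $\Lambda$, and hence by $G_v$ (Howe--Moore). So $\pi$ is trivial, and $b\circ\varphi$ is a non-zero homomorphism $\Gamma\to\mathbb C$. This contradicts (A2).
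\end{proof}

\begin{lemma}\label{normal}
Suppose that $H$ has property (T). Let $\Delta$ be a finitely generated group with dense image in $H$, and suppose that $\ell(\gamma)=o(\|\gamma\|)$ on $\Delta$. Then $H$ has a compact open normal subgroup.
\end{lemma}

\begin{proof}
The group $H$ is compactly generated and unimodular. By \eqref{gen}, $d(U,hUh^{-1})=o(n)$ uniformly for $h\in\Sigma^n$. Let $\pi$ be the conjugation representation on $L^2(H)$, and let $\nu$ be the normalized Haar measure on $\Sigma$. Then $\langle\pi(\nu)^n1_U,1_U\rangle\ge e^{-o(n)}$, so $\|\pi(\nu)\|=1$. Thus $\pi$ has almost invariant vectors, and by property (T) it has a non-zero invariant vector. Now apply Lemmas~\ref{vector} and~\ref{center}.
\end{proof}

\section{Proof of Theorem~\ref{main}}

\subsection{Proof of part 1}
The outer property is invariant under commensurability \cite[Proposition 5.1]{SW}, so we may take $\Gamma=\GG(\OO)$. Let $\varphi(\Gamma)$ commensurate $\Lambda<\Delta$. We may assume that $\Lambda$ and $\varphi(\Gamma)$ generate $\Delta$. By Proposition~\ref{kazh}, $\Gamma$ normalizes a compact open subgroup of $\RCom\Delta\Lambda$. The preimage of this subgroup in $\Delta$ is commensurable with $\Lambda$ and is normalized by $\varphi(\Gamma)$. \qed

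\subsection{Proof of part 2}
Let $\Lambda<\Gamma$ be infinite and commensurated. We may assume that $\Gamma\le\GG(\OO_S)$. Put $\Gamma_\infty=\Gamma\cap\GG(\OO)$. The main point is the following.

\begin{proposition}\label{contains}
$\Lambda\cap\Gamma_\infty$ has finite index in $\Gamma_\infty$.
\end{proposition}

\begin{proof}
Finite subgroups of $GL_n(K)$ have bounded order. So $\Lambda\cap\GG(\OO_{S_0})$ is infinite for some finite $S_0\subseteq S$, which we may take of rank at least $2$. We may therefore assume that $S$ is finite.

\medskip
\noindent{\bf Step 1: $\Lambda\cap\Gamma_\infty$ is infinite.}
A similar commutator argument is used for unipotent elements in \cite{SVW}. Choose $\gamma\in\Gamma_\infty$ of infinite order. By Theorem~\ref{sub} and \eqref{scale}, applied to $\RCom\Gamma\Lambda$, the element $\gamma$ normalizes a subgroup $\Lambda'<\Gamma$ commensurable with $\Lambda$. The identity component of the Zariski closure of $\Lambda'$ is non-trivial and is normalized by $\Gamma$. So $\Lambda'$ is Zariski dense.

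Suppose that $\Lambda'\cap\Gamma_\infty$ is finite, and let $\lambda\in\Lambda'$. Since $\lambda$ commensurates $\Gamma_\infty$, the commutator $\lambda\gamma^n\lambda^{-1}\gamma^{-n}$ lies in $\Lambda'\cap\Gamma_\infty$ for infinitely many $n$. Two of these commutators coincide, so $\lambda$ commutes with a non-zero power of $\gamma$. Hence $\Lambda'$ centralizes the identity component of the Zariski closure of $\langle\gamma\rangle$. This is impossible, as $\GG$ has finite center.

Now replace $\Lambda$ by $\Lambda\cap\Gamma_\infty$, which is infinite and is still commensurated by $\Gamma$.

\medskip
\noindent{\bf Step 2: the case of $\infty$-rank at least $2$.}
We may take $\Gamma=\Gamma_\infty$. By (A2), it suffices to show that $\Lambda$ is commensurable with a normal subgroup. If $G_\infty$ has only one factor, this follows from part {\bf 1}.

Otherwise $\Gamma$ is dense in each factor $G_v$. If $\Lambda$ were bounded in $G_v$, its closure would be an infinite compact Lie group whose Lie algebra is normalized by $G_v$. This is impossible, as $G_v$ is simple and non-compact. So $\RCom\Gamma\Lambda$ has property (T), by Proposition~\ref{T}. By Theorem~\ref{sub} and Lemma~\ref{normal}, it has a compact open normal subgroup, as required.

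\medskip
\noindent{\bf Step 3: reduction in the case of $\infty$-rank one.}
We may assume that $S=S_\infty\cup\{v\}$, so that $G_S=G_\infty\times G_v$. Let $\bar G$ be the simple group $G_v/Z(G_v)$. Let $H$ be the closure of the image of $\Gamma$ in $(\RCom\Gamma\Lambda)\times\bar G$, and let $\rho:H\to\bar G$ be the projection. The closure $U$ of $\Lambda$ in $H$ is open, with preimage $\Lambda$ in $\Gamma$. It is compact because $\Lambda\le\Gamma_\infty$.

The closure of $\Lambda$ in $G_v$ is an infinite compact $p$-adic Lie group. Its Lie algebra is normalized by the dense subgroup $\Gamma$, so this closure is open. Thus $\rho$ is open with dense image, and so is onto.

Let $N=\ker\rho$, and let $J<\bar G$ be the image of $\GG(\OO_v)$. The preimage $\Gamma_1<\Gamma$ of $J$ contains $\Gamma_\infty$ with finite index, and is dense in $\rho^{-1}(J)$. It suffices to prove that \emph{$N$ is locally elliptic}. Indeed, $\rho^{-1}(J)$ is then locally elliptic and has a finitely generated dense subgroup, so it is compact. This gives $[\Gamma_1:\Lambda]=[\rho^{-1}(J):U]<\infty$.

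Divide $H$ by the locally elliptic radical of $N$, and keep the names $H$, $N$, $U$ and $\rho$ for the resulting objects. Now $N$ has no non-trivial locally elliptic closed normal subgroup, and we must show that $N=\{e\}$.

\medskip
\noindent{\bf Step 4: the centralizer $Z$ of $N$ in $H$ maps onto $\bar G$.}
Let $V$ be an integrable family on $G_S$, as provided by (A3). Choose $a$ in a split torus of $G_v$, generating an unbounded subgroup. Its scale in $\bar G$ satisfies $s(a)>1$ \cite{Gl}. Let $x_v$ denote the image in $\bar G$ of $x\in G_S$. Then $w(x)=d(\rho(V(x)),x_vJx_v^{-1})$ is a finite function on $X$. Indices do not increase under $\rho$, so \eqref{tri} gives
$$\log\,[V(xa^n):V(xa^n)\cap V(x)]\ge n\log s(a)-w(x)-w(xa^n).$$
Choose $M$ with $m\{w\le M\}\ge3/4$. The left side is non-negative, and is at least $n\log s(a)-2M$ on a set of measure at least $1/2$. Hence $\delta(a)>0$.

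Form the groups $C(g)$ of Section~\ref{contr}, taking for $D$ the group generated by $a$, by $Z(G_v)$ and by a countable dense subgroup of $G_\infty$. Translation is continuous in measure, so by \eqref{inv} the map $C$ is essentially invariant under $G_\infty\times Z(G_v)$. It therefore defines a $\Gamma$-equivariant measurable map $C:\bar G\to\operatorname{Sub}(H)$.

The group $H$ acts on such maps by $(hC)(g)=h\,C(\rho(h)^{-1}g)\,h^{-1}$. This action is continuous for local convergence in measure. The dense subgroup $\Gamma$ fixes $C$, so $H$ does too. Using a countable dense subset of $N$, we conclude that $N$ normalizes $C(g)$ for almost every $g$.

For such $g$, the group $C(g)\cap N$ is a locally elliptic closed normal subgroup of $N$, and so is trivial. Since $[C(g),N]\subseteq C(g)\cap N$, we get $C(g)\le Z$. By Proposition~\ref{modulus}, $C(g)\ne\{e\}$ on a set of positive measure. So $\rho(Z)$ is a non-trivial normal subgroup of $\bar G$. Hence $\rho(Z)=\bar G$ and $H=ZN$.

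\medskip
\noindent{\bf Step 5: $H/Z$ is compact.}
Let $\Lambda_1<\Gamma$ be the preimage of the open subgroup $UZ$. It contains $\Lambda$, which is infinite and discrete in $G_\infty$, and it is dense in $\rho(UZ)=\bar G$. So it is unbounded in both factors. By Proposition~\ref{T}, $H/Z$ has property (T).

The group $\Gamma_1$ is dense in $H/Z$, because its closure in $H$ contains $N$. By Theorem~\ref{sub} and Lemma~\ref{normal}, $H/Z$ has a compact open normal subgroup. The group $\Gamma$ maps onto the corresponding discrete quotient, with kernel commensurable with $\Lambda_1$. By (A2) this quotient is finite.

\medskip
\noindent{\bf Step 6: $N$ is trivial.}
The surjection $N\to H/Z$ is open, and its kernel is the center $A$ of $N$. Hence $(U\cap N)A$ has finite index in $N$, and $U\cap N$ has finitely many conjugates in $N$. Their intersection is a compact open normal subgroup of $N$, so it is trivial. Thus $N$ is discrete and $[N:A]<\infty$.

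By Schur's theorem $[N,N]$ is finite, and hence trivial. The torsion subgroup of $N$ is locally elliptic, so it is trivial too. Thus $N$ is a torsion-free abelian group. It follows that $N\le Z$, so $H=Z$ and $N$ is central in $H$.

The group $\bar G$ acts properly on its contractible building, with a chamber as strict fundamental domain. Its continuous cohomology $H^2(\bar G,\RR)$ therefore vanishes \cite[X.2]{BoW}. Since $N$ is discrete, $\rho$ has a continuous section. Hence every homomorphism $N\to\RR$ extends to a continuous homomorphism $H\to\RR$. By (A2) and the density of $\Gamma$, the extension is zero. A torsion-free abelian group with no non-zero homomorphism to $\RR$ is trivial. So $N=\{e\}$.
\end{proof}

We return to the original $S$ and $\Lambda$. The rest of the argument is known (\cite[Lemma 2.8]{LZ}, \cite[Propositions 6.8 and 6.9]{SW}), and we include it for completeness.

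Let $O$ be the closure of $\Lambda$ in the restricted product of the groups $G_v$, $v\in S\setminus S_\infty$. It is open, by Proposition~\ref{contains} and strong approximation. Let $T$ be the set of those $v$ at which $O$ has unbounded projection. For $v\in T$ the projection is all of $G_v$, by (A1). It normalizes the open subgroup $O\cap G_v$, so $G_v\le O$. For $v\notin T$ the projection is compact, and for almost all such $v$ it equals the maximal compact subgroup $\GG(\OO_v)$. So $O$ is the product of the restricted product over $T$ with a compact open subgroup of the complementary factor.

Consequently $\Gamma'=\GG(\OO_S)\cap O$ is $(S_\infty\cup T)$-arithmetic. As $\Lambda$ is dense in $O$, we have $\Gamma'=\Lambda\,(\Gamma'\cap\GG(\OO))$. By Proposition~\ref{contains}, $[\Gamma':\Lambda]<\infty$. This proves part {\bf 2}. \qed

\section{Theorem~\ref{main} and beyond}\label{beyond}

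\subsection{Extension of homomorphisms}
As observed in \cite[\S7.1]{SW}, a standard description yields a rigidity statement. The one below extends the dichotomy of \cite[Theorem 1.4]{SW} to our setting. Let $\widehat\Gamma$ be the completion of $\Gamma$ in the topology defined by the finite index subgroups of $\Gamma\cap\GG(\OO)$. When the congruence kernel of $\GG(\OO)$ is trivial, $\widehat\Gamma$ is the closure of $\Gamma$ in the group of finite adelic points of $\GG$.

\begin{corollary}
Let $\Gamma$ be as in part {\bf 2} of Theorem~\ref{main}, and let $\varphi$ be a homomorphism from $\Gamma$ to any t.d.l.c.\ group $H$. Then $\varphi$ has finite kernel and discrete image, or it extends continuously to $\widehat\Gamma$.
\end{corollary}

\begin{proof}
The groups $\varphi^{-1}(U)$, for $U<H$ compact and open, are commensurated and mutually commensurable. If they are finite, the first alternative holds. Otherwise each of them contains a finite index subgroup of $\Gamma\cap\GG(\OO)$. Then $\varphi$ is continuous for the topology above, and it extends because $H$ is complete.
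\end{proof}

\subsection{The remaining cases, and a question}
If $\GG(\OO)$ is finite, or if $K$ is replaced by a function field, there is no archimedean flow to which Theorem~\ref{zero} can be applied. The drift at a finite place can indeed be positive, as Step 4 shows. Our argument does not decide the conjecture in these cases.

Part {\bf 1} of Theorem~\ref{main} omits the case in which every factor of $G_\infty$ is locally isomorphic to some $SO(n,1)$ or $SU(n,1)$. There Theorem~\ref{sub} shows that each individual element of the lattice normalizes a compact open subgroup of $H$. For $SL_2(\OO)$ a common one exists, by \cite{SW}.

\medskip
\noindent{\bf Question.} Does every irreducible lattice in a product of at least two such groups have the outer commensurator-normalizer property?

\end{document}
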